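\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\st}{\: :\:}

\title[Automorphism groups of free algebras]{The Bergman and small index properties for automorphism groups of free algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\FF$ be a free algebra of infinite rank in an arbitrary variety, for instance a free group, a free solvable or Burnside group, a polynomial algebra, or a free associative or Lie algebra. We prove that $\Aut\FF$ has the Bergman property and the small index property, is perfect, and is the normal closure of an involution. For free groups this answers questions of Bergman and Tolstykh. In countable rank we also obtain automatic continuity.
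The proof has two parts. First, adapting an idea of Mayr and Ru\v{s}kuc, we find a subgroup $K$ and a tuple of permutations of the basis whose translates by tuples from $K$ are all conjugate. Then we show that every automorphism is a product of three elements of $K$ and four permutations of the basis.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is the theorem below.

\begin{thm} \label{thm:main}
Let $\V$ be a non-trivial variety of algebras, let $\FF$ be the free algebra of infinite rank $\kappa$ in $\V$, and let $G:=\Aut\FF$.
\begin{enumerate}
\item \label{it:berg}
$G$ has the Bergman property and is not the union of a chain of at most $\kappa$ proper subgroups.
\item \label{it:perf}
$G$ is the normal closure of an involution, and each of its elements is a product of four commutators.
\item \label{it:sip}
Every subgroup of index at most $\kappa$ in $G$ contains the pointwise stabiliser of fewer than $\kappa$ elements of $\FF$.
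\item \label{it:ac}
If $\kappa=\aleph_0$, then every subgroup of index less than $2^{\aleph_0}$ in $G$ is open, and every homomorphism from $G$ to a separable topological group is continuous.
\end{enumerate}
\end{thm}

Operations are finitary, but there may be any number of them. The topology on $G$ is that of pointwise convergence on the discrete set $\FF$.

Since nothing is assumed about $\V$, the theorem covers all relatively free groups, free modules over any ring, polynomial algebras, and free associative and Lie algebras. The proof needs no description of the automorphisms of these algebras, in finite or in infinite rank.

Two special cases have been asked about explicitly. After proving that infinite symmetric groups have the property now named after him \cite{Be:GIS}, Bergman asked whether the same holds for the automorphism group of a free group of infinite rank \cite[Problem 16.89]{KN}. Tolstykh proved this for countable rank \cite{To:BP}. He asked further whether, for any infinite rank, this group is the normal closure of one element or even of an involution, and whether it is perfect \cite[Problems 16.90, 16.92]{KN}. Parts \eqref{it:berg} and \eqref{it:perf} answer all of these questions positively.

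Secondly, Bryant and Evans \cite{BE:SIP} proved the small index property for certain relatively free groups of countable rank. They left open the case of the variety generated by a finite non-abelian simple group; see also \cite[Section 7]{MR:AG}. Part \eqref{it:ac} gives the property in every variety. Earlier results are reviewed in Section~\ref{sec:earlier}.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

Our starting point is the proof by Mayr and Ru\v{s}kuc \cite{MR:AG} that filtered Boolean powers of finite simple non-abelian Mal'cev algebras have ample generics. There the automorphism group is a semidirect product $K\rtimes H$. Their key lemma says that if a generic tuple of $H$ is multiplied by any tuple from $K$, the result is conjugate to the original tuple \cite[Lemma 6.1]{MR:AG}. The conjugating element is put together piece by piece from a labelling of a graph, and through it $K\rtimes H$ inherits ample generics from $H$.

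We want $G$ to inherit its properties in a similar way from the group $S$ of permutations of a basis $X$. There are three difficulties.
\begin{enumerate}
\item
For uncountable $\kappa$ the group $G$ is not Polish, so Baire category does not supply suitable tuples.
\item
$S$ need not have a normal complement in $G$.
\item
For countable $\kappa$ we cannot assume that automorphisms are approximated by automorphisms of free factors of finite rank.
\end{enumerate}

We deal with the first by writing the tuple down. It is a basis $(h_i)_{i<\kappa}$ of a free subgroup $H\leq S$ that acts freely on $X$. This subgroup normalises a group $K$ of block triangular automorphisms, and every translate $(u_ih_i)_{i<\kappa}$ with $u_i\in K$ is conjugate to $(h_i)_{i<\kappa}$ (Lemma~\ref{la:transconj}). As the tuple is infinite, one conjugating element encodes $\kappa$ elements of $K$. This leads to the Bergman property. In the other direction, one non-trivial element of $K$ gives $2^\kappa$ translates, and this leads to the small index property.

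The other two difficulties are removed by the factorisation
\[ G=SKSKSKS \]
of Theorem~\ref{thm:fact}. For uncountable $\kappa$ it comes from a closure argument. For countable $\kappa$ we interleave two bases and use sparse subsets of them to enlarge finitely generated subalgebras to a chain of free factors.

Some further ingredients have precedents. For an unrestricted wreath product, Lemma~\ref{la:transconj} reduces to a commutator calculation of the kind used by B.H.~and H.~Neumann \cite{NN:ETG} and by Galvin \cite{Ga:GCS}. Bounding an index from below by counting conjugating elements, as in Lemma~\ref{la:count}, is the method of Hodges, Hodkinson, Lascar and Shelah \cite{HHLS:SIP}. The use of spare generators in Section~\ref{sec:countable} is related to the Eilenberg swindle and to Kuiper's argument in \cite{Ku:HTU}.

\medskip

The rest of this section contains background. Section~\ref{sec:bases} collects facts about bases, Section~\ref{sec:trans} treats translates, and Section~\ref{sec:fact} proves the factorisation. These are combined in Section~\ref{sec:proofs}, and Section~\ref{sec:qus} lists some questions.

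\subsection{Notation}
We keep $\V,\FF,\kappa,G$ as in Theorem~\ref{thm:main} and write
\begin{itemize}
\item
$X$ for a fixed free generating set of $\FF$,
\item
$S$ for $\Sym X$, regarded as a subgroup of $G$,
\item
$\gen{Y}$ for the subalgebra generated by $Y\subseteq\FF$ (it is empty if $Y=\emptyset$ and there are no constants),
\item
$G_{(E)}$ and $S_{(E)}$ for the pointwise stabilisers of $E\subseteq X$,
\item
$[a,b]:=aba^{-1}b^{-1}$, with maps composed from right to left,
\item
$Y\sqcup Z$ for a union that is asserted to be disjoint,
\item
$Y_{<\alpha}:=\bigcup_{\beta<\alpha}Y_\beta$ for a family of sets with a well-ordered index set, and likewise $Y_{\leq\alpha}$ and $Y_{>\alpha}$.
\end{itemize}
A map \emph{preserves} a set if it maps that set onto itself.

\subsection{The Bergman and small index properties} \label{sec:earlier}

A group has the \emph{Bergman property} if its Cayley graph with respect to every generating set has finite diameter. The \emph{small index property} is the statement in Theorem~\ref{thm:main}\eqref{it:sip} or, in countable rank, the stronger first statement in \eqref{it:ac}. The second statement in \eqref{it:ac} is \emph{automatic continuity}. Apart from the variety of sets (Section~\ref{sec:sym}), the closest earlier results that we know of are as follows.
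\begin{itemize}
\item
For vector spaces, Evans \cite{Ev:SSI} proved the small index property in countable dimension, and Tolstykh \cite{To:IGL} the Bergman property.
\item
For the free Boolean algebra of countable rank, the small index property is due to Truss \cite{Tr:IPG}, the Bergman property to Droste and G\"obel \cite{DG:UC}, and automatic continuity to Rosendal and Solecki \cite{RS:AC}.
\item
Bryant and Evans \cite{BE:SIP} proved the small index property for those relatively free groups of countable rank whose automorphisms can be approximated as in item (3) above. This includes the absolutely free group. Bryant and Roman'kov \cite{BR:AG} developed this approach for other relatively free algebras, and showed that the automorphism group of the free group of countable rank is perfect.
\item
Tolstykh proved the Bergman property for the free group of countable rank and for free nilpotent groups of any infinite rank \cite{To:BP}. For the latter he also proved the small index property \cite{To:SIP}.
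\end{itemize}

We will deduce the Bergman property from the following more precise statement.

\begin{thm} \label{thm:ST}
For every subset $A\subseteq G$ with $|A|\leq\kappa$ there is a conjugate $T$ of $S$ in $G$ such that $A\subseteq STSTSTS$.
\end{thm}

The argument uses so little about free algebras that it also applies to Cremona groups in infinitely many variables.

\begin{cor} \label{cor:fields}
Let $k$ be a field and $X$ a set of $\kappa$ indeterminates. Theorems~\ref{thm:main} and~\ref{thm:ST} remain true with the field $k(X)$ in place of $\FF$ and $\Aut(k(X)/k)$ in place of $G$.
\end{cor}

\subsection{Varieties and free algebras} \label{sec:algebra}

Our reference for universal algebra is \cite{BS:CUA}. A \emph{variety} is a class of algebras defined by identities. It is \emph{non-trivial} if it has a member with more than one element.

A subset $Y$ of $\FF$ is \emph{independent} if every map from $Y$ to an algebra in $\V$ extends to a homomorphism on $\gen{Y}$. Equivalently, whenever $s(y_1,\dots,y_n)=t(y_1,\dots,y_n)$ for terms $s,t$ and distinct $y_1,\dots,y_n\in Y$, the identity $s\approx t$ holds in $\V$. An independent set $Y$ is called a \emph{basis} of $\gen{Y}$.

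Pointwise stabilisers in $G$ are again automorphism groups of free algebras. For $E\subseteq X$, let $\V_E$ be the variety obtained from $\V$ by adding a constant symbol for each element of $E$, and no new identities. Then $\FF$, with each new symbol interpreted as itself, is free on $X\setminus E$ in $\V_E$, and its automorphism group is $G_{(E)}$. So for $|E|<\kappa$ every general result about the pair $G,S$ also holds for the pair $G_{(E)},S_{(E)}$.

The subgroups $G_{(E)}$ with $E\subseteq X$ finite form a neighbourhood base at the identity of $G$. In particular $S$ carries its usual topology.

\subsection{Infinite symmetric groups} \label{sec:sym}

We rely on the following known facts.

\begin{thm} \label{thm:sym}
Let $S=\Sym X$ for a set $X$ of infinite cardinality $\kappa$.
\begin{enumerate}
\item \label{it:Sberg}
$S$ has the Bergman property \cite{Be:GIS} and is not the union of a chain of at most $\kappa$ proper subgroups \cite{MN:SIS}.
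\item \label{it:Sperf}
The normal closure of a permutation that moves $\kappa$ points is $S$ \cite{Ba:KG}, and every element of $S$ is a commutator \cite{Or:SRC}.
\item \label{it:Ssip}
Let $N\leq S$ have index at most $\kappa$, or index less than $2^{\aleph_0}$ if $\kappa=\aleph_0$. Then $S_{(E)}\leq N$ for some $E\subseteq X$ with $|E|<\kappa$ \cite{DNT:SSI}.
\item \label{it:Sac}
If $\kappa=\aleph_0$, then every homomorphism from $S$ to a separable topological group is continuous \cite{KR:TAG}.
\end{enumerate}
\end{thm}

\section{Bases} \label{sec:bases}

Apart from the passage to $\V_E$, the next lemma contains everything that we will use about free algebras. We refer to its last part as \emph{exchange}.

\begin{lemma} \label{la:bases}
Let $Y,Y',Z\subseteq\FF$.
\begin{enumerate}
\item \label{it:fin}
$Y$ is independent if and only if all its finite subsets are. Every element of $\gen{Y}$ lies in $\gen{Y_0}$ for some finite $Y_0\subseteq Y$.
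\item \label{it:irr}
If $Y$ is independent and $y\in Y$, then $y\notin\gen{Y\setminus\{y\}}$.
\item \label{it:iso}
If $Y,Y'$ are independent, then every bijection $Y\to Y'$ extends to a unique isomorphism $\gen{Y}\to\gen{Y'}$. Isomorphisms between subalgebras take independent sets to independent sets.
\item \label{it:exch}
If $Y\sqcup Z$ is independent and $Y'$ is a basis of $\gen{Y}$, then $Y'\sqcup Z$ is a basis of $\gen{Y\cup Z}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts \eqref{it:fin} and \eqref{it:iso} follow from the definitions, since a term involves finitely many variables.

\eqref{it:irr}
Otherwise $\V$ satisfies an identity $y\approx t$ in which $y$ does not occur in $t$. Then $\V$ is trivial.

\eqref{it:exch}
By \eqref{it:irr} the set $Z$ is disjoint from $\gen{Y}$, and so from $Y'$. Clearly $\gen{Y'\cup Z}=\gen{Y\cup Z}$. Let $f$ map $Y'\cup Z$ to an algebra in $\V$, and extend $f|_{Y'}$ to a homomorphism $f'$ on $\gen{Y'}=\gen{Y}$. The map $f'|_Y\cup f|_Z$ extends to a homomorphism on $\gen{Y\cup Z}$. This agrees with $f'$ on $\gen{Y}$, so it extends $f$.
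\end{proof}

Next we show how to assemble one automorphism from pieces of many.

\begin{lemma} \label{la:assemble}
Let $(X_\alpha)$ be a partition of $X$ with a well-ordered index set. For each $\alpha$, let $W_\alpha\subseteq X_{<\alpha}$, and let $g_\alpha\in G$ preserve both $\gen{W_\alpha}$ and $\gen{W_\alpha\cup X_\alpha}$. Then there is $f\in G$ that agrees with $g_\alpha$ on $X_\alpha$ for every $\alpha$. Moreover $f$ preserves all $\gen{X_{<\alpha}}$ and $\gen{X_{\leq\alpha}}$.
\end{lemma}

\begin{proof}
Define $f$ on $X$ by $f(x):=g_\alpha(x)$ for $x\in X_\alpha$. Then $g_\alpha(W_\alpha)\sqcup f(X_\alpha)$ is a basis of $\gen{W_\alpha\cup X_\alpha}$, and $\gen{g_\alpha(W_\alpha)}=\gen{W_\alpha}$. By exchange, $W_\alpha\sqcup f(X_\alpha)$ is a basis of $\gen{W_\alpha\cup X_\alpha}$ too. Substituting it for $W_\alpha\cup X_\alpha$ in $X_{\leq\alpha}$, we see that
\begin{equation} \label{eq:step}
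X_{<\alpha}\sqcup f(X_\alpha) \text{ is a basis of } \gen{X_{\leq\alpha}}.
\end{equation}

We prove by induction that $f$ maps $X_{\leq\alpha}$ bijectively onto a basis of $\gen{X_{\leq\alpha}}$. If this holds for all indices below $\alpha$, then $f$ maps $X_{<\alpha}$ bijectively onto a basis of $\gen{X_{<\alpha}}$ by Lemma~\ref{la:bases}\eqref{it:fin}. So we may exchange $X_{<\alpha}$ for $f(X_{<\alpha})$ in \eqref{eq:step}. As $f$ is injective on $X_\alpha$, this gives the assertion for $\alpha$.

By Lemma~\ref{la:bases}\eqref{it:fin} once more, $f$ maps $X$ bijectively onto a basis of $\FF$. Hence it extends to an automorphism, which has the stated properties.
\end{proof}

\section{Translates and conjugates} \label{sec:trans}

Let $H$ be the absolutely free group with basis $(h_i)_{i<\kappa}$. Since $|H|=\kappa$, we may identify $X$ with $\kappa\times H\times\kappa$. We regard $H$ as a subgroup of $S$ by letting
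\[ h(\alpha,\gamma,\xi):=(\alpha,h\gamma,\xi). \]
For $\alpha<\kappa$ and $\gamma\in H$ put
\begin{align*}
X_{\alpha,\gamma}&:=\{\alpha\}\times\{\gamma\}\times\kappa, &
W_\alpha&:=\bigcup\{X_{\beta,\delta}\st\beta<\alpha,\ \delta\in H\},\\
L_\alpha&:=\gen{W_\alpha}, &
L_{\alpha,\gamma}&:=\gen{W_\alpha\cup X_{\alpha,\gamma}},
\end{align*}
and define the subgroup
\[ K:=\{u\in G\st u \text{ preserves } L_{\alpha,\gamma} \text{ for all } \alpha<\kappa,\ \gamma\in H\}. \]
Elements of $K$ also preserve each $L_\alpha$, because it is generated by the $L_{\beta,\delta}$ with $\beta<\alpha$. For $h\in H$ we have $h(L_{\alpha,\gamma})=L_{\alpha,h\gamma}$. Thus $H$ normalises $K$ and meets it trivially, so that $K\rtimes H\leq G$.

The following is our counterpart of \cite[Lemma 6.1]{MR:AG}. The graph that we label is the Cayley graph of $H$. It is a tree, so there are no cycles to obstruct the labelling.

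\begin{lemma} \label{la:transconj}
For every $(u_i)_{i<\kappa}\in K^\kappa$ there is $c\in K$ with
\[ ch_ic^{-1}=u_ih_i \quad\text{for all } i<\kappa. \]
\end{lemma}

\begin{proof}
Let $\rho\colon H\to K\rtimes H$ be the homomorphism with $\rho(h_i)=u_ih_i$. Then $\rho(\gamma)\in K\gamma$ for all $\gamma\in H$, so we have a labelling
\[ \mu\colon H\to K,\ \gamma\mapsto\rho(\gamma)\gamma^{-1}. \]
Well-order $H$ arbitrarily and order $\kappa\times H$ lexicographically, comparing first coordinates first. Then $W_\alpha$ is a union of blocks preceding $X_{\alpha,\gamma}$, and $\mu(\gamma)$ preserves $L_\alpha$ and $L_{\alpha,\gamma}$. By Lemma~\ref{la:assemble} there is $c\in G$ with
\[ c(x)=\mu(\gamma)(x) \quad\text{for all } x\in X_{\alpha,\gamma}. \]
The blocks in $W_\alpha$ form an initial segment, so the same lemma shows that $c$ preserves $L_\alpha$. Consequently
\[ c(L_{\alpha,\gamma})=\gen{L_\alpha\cup\mu(\gamma)(X_{\alpha,\gamma})}=\mu(\gamma)(L_{\alpha,\gamma})=L_{\alpha,\gamma}, \]
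and $c\in K$.

Let $h\in H$ and $x\in X_{\alpha,\gamma}$. Then $h(x)\in X_{\alpha,h\gamma}$, and so
\[ ch(x)=\mu(h\gamma)h(x)=\rho(h)\rho(\gamma)\gamma^{-1}(x)=\rho(h)c(x). \]
Thus $ch=\rho(h)c$. Taking $h=h_i$ finishes the proof.
\end{proof}

\begin{lemma} \label{la:count}
Suppose that $G$ is covered by fewer than $2^\kappa$ subsets. For every $u\in K$ there are $h\in S$ and elements $a,b$ of one of these subsets such that $u=[ab^{-1},h]$.
\end{lemma}

\begin{proof}
For each $I\subseteq\kappa$, Lemma~\ref{la:transconj} gives $c_I\in K$ with
\[ c_Ih_ic_I^{-1}=\begin{cases} uh_i & \text{if } i\in I,\\ h_i & \text{if } i\notin I.\end{cases} \]
There are distinct $I,J\subseteq\kappa$ for which $a:=c_I$ and $b:=c_J$ lie in the same member of the cover. By symmetry we may assume that there is $i\in I\setminus J$. Then $b$ commutes with $h_i$, whence $[ab^{-1},h_i]=ah_ia^{-1}h_i^{-1}=u$.
\end{proof}

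\section{Factorising automorphisms} \label{sec:fact}

In this section we show that $S$ and $K$ generate $G$ in a bounded number of steps.

\begin{thm} \label{thm:fact}
Every $g\in G$ can be written as $g=u_1u_2u_3\pi$, where $\pi\in S$ and each $u_j$ is conjugate under $S$ to an element of $K$. In particular $G=SKSKSKS$.
\end{thm}

Let $P$ be a basis of $\FF$. We call $u\in G$ \emph{padded} with respect to $P$ if there is a partition $(P_\alpha)_{\alpha<\kappa}$ of $P$ such that for every $\alpha<\kappa$
\begin{itemize}
\item $u$ preserves $\gen{P_{\leq\alpha}}$, and
\item $u$ fixes $\kappa$ elements of $P_{>\alpha}$.
\end{itemize}
In that case $u$ preserves every $\gen{P_{<\alpha}}$ as well. For $f\in G$, the conjugate $fuf^{-1}$ is padded with respect to $f(P)$.

\begin{lemma} \label{la:padded}
If $u$ is padded with respect to $X$, then $\pi^{-1}u\pi\in K$ for some $\pi\in S$.
\end{lemma}

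\begin{proof}
Let $(P_\alpha)_{\alpha<\kappa}$ be a partition of $X$ as in the definition. Choose pairwise distinct elements
\[ r(\alpha,\gamma,\xi)\in P_{>\alpha} \quad\text{for } (\alpha,\gamma,\xi)\in\kappa\times H\times\kappa, \]
all fixed by $u$. This can be done by a recursion of length $\kappa$, since at each step there are $\kappa$ candidates and fewer than $\kappa$ have been used. Let $R$ be the set of chosen elements, and put
\begin{align*}
Z_{\alpha,1}&:=\{r(\alpha,1,\xi)\st\xi<\kappa\}\cup(P_\alpha\setminus R),\\
Z_{\alpha,\gamma}&:=\{r(\alpha,\gamma,\xi)\st\xi<\kappa\} \quad\text{for } \gamma\in H\setminus\{1\}.
\end{align*}
These sets partition $X$ and have cardinality $\kappa$. So there is $\pi\in S$ with $\pi(X_{\alpha,\gamma})=Z_{\alpha,\gamma}$ for all $\alpha,\gamma$.

An element of $P_\beta$ lies either in $Z_{\beta,1}$ or, if it belongs to $R$, in some $Z_{\beta',\gamma}$ with $\beta'<\beta$. It follows that $\pi(W_\alpha\cup X_{\alpha,\gamma})$ is the union of a subset of $R$ with $P_{\leq\alpha}$ if $\gamma=1$, and with $P_{<\alpha}$ if $\gamma\neq1$. Now $u$ fixes $R$ pointwise and preserves $\gen{P_{\leq\alpha}}$ and $\gen{P_{<\alpha}}$. Hence $u$ preserves $\pi(L_{\alpha,\gamma})$ in both cases, which means that $\pi^{-1}u\pi\in K$.
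\end{proof}

It remains to write automorphisms in terms of padded ones. The argument depends on whether $\kappa$ is countable.

\subsection{Uncountable rank}

\begin{proof}[Proof of Theorem~\ref{thm:fact} for $\kappa>\aleph_0$]
Let $g\in G$. For each $y\in X$ choose a finite subset of $X$ that generates a subalgebra containing $g(y)$ and $g^{-1}(y)$. Closing under these choices, we find for each $x\in X$ a countable set $Y_x\subseteq X$ containing $x$ such that $g$ preserves $\gen{Y_x}$.

Enumerate $X$ in order type $\kappa$. For $\alpha<\kappa$ define recursively
\[ P_\alpha:=Y_x\setminus P_{<\alpha}, \text{ where } x \text{ is the first element of } X\setminus P_{<\alpha}. \]
Such an $x$ exists because $|P_{<\alpha}|\leq|\alpha|\cdot\aleph_0<\kappa$. The $P_\alpha$ are non-empty and partition $X$. Each $P_{<\alpha}$ and each $P_{\leq\alpha}$ is a union of sets $Y_x$, so $g$ preserves the subalgebras that they generate.

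By Lemma~\ref{la:assemble} there is $u_1\in G$ that agrees with $g$ on $P_\alpha$ for even ordinals $\alpha$, fixes $P_\alpha$ pointwise for odd $\alpha$, and preserves every $\gen{P_{\leq\alpha}}$. Then $u_2:=u_1^{-1}g$ preserves every $\gen{P_{\leq\alpha}}$ and fixes $P_\alpha$ pointwise for even $\alpha$. Between any $\alpha<\kappa$ and $\kappa$ there are $\kappa$ ordinals of each parity. Thus $u_1$ and $u_2$ are padded with respect to $X$. Lemma~\ref{la:padded} now gives the theorem with $u_3=\pi=1$.
\end{proof}

\subsection{Countable rank} \label{sec:countable}

Now let $\kappa=\aleph_0$. By Lemma~\ref{la:bases}\eqref{it:fin},\eqref{it:irr}, every basis of $\FF$ is countably infinite.

A \emph{flag} is a chain $A_0\subseteq A_1\subseteq\cdots$ of subalgebras with union $\FF$ such that $A_0$ is not finitely generated and no $A_{n+1}$ is generated by $A_n$ together with a finite set. An infinite subsequence of a flag is a flag. A basis $P$ of $\FF$ is \emph{adapted} to the flag if $A_n=\gen{A_n\cap P}$ for all $n$. Two bases $P,Q$ of $\FF$ are \emph{adjacent} if both are adapted to one flag, no member of which contains $P\cap Q$.

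\begin{lemma} \label{la:adjacent}
If $P$ and $Q$ are adjacent, then $v(P)=Q$ for some $v\in G$ that is padded with respect to $P$.
\end{lemma}

\begin{proof}
Let $(A_n)$ be a flag witnessing adjacency, and let $A_{-1}:=\emptyset$. The sets
\[ P_n:=P\cap(A_n\setminus A_{n-1}) \quad\text{and}\quad Q_n:=Q\cap(A_n\setminus A_{n-1}) \]
partition $P$ and $Q$, respectively. They are all countably infinite by the definition of a flag, and $P_n\cap Q_n\neq\emptyset$ for infinitely many $n$. Choose bijections $P_n\to Q_n$ that have a fixed point whenever $P_n\cap Q_n\neq\emptyset$. Their union extends to an automorphism $v$. For each $n$, it preserves $\gen{P_{\leq n}}=A_n=\gen{Q_{\leq n}}$ and fixes infinitely many elements of $P_{>n}$.
\end{proof}

Let $B$ and $B'$ be finite parts of two bases with $B\subseteq\gen{B'}$. There is no reason for $B$ to extend to a basis of $\gen{B'}$. It does extend once infinitely many free generators have been added.

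\begin{lemma} \label{la:stable}
Let $B,B'$ be finite sets, each contained in a basis of $\FF$, with $B\subseteq\gen{B'}$. Let $D\subseteq\FF$ be a finite or countably infinite set such that $B'\sqcup D$ is independent.
\begin{enumerate}
\item \label{it:st1}
$B\sqcup D$ is independent.
\item \label{it:st2}
If $D$ is infinite, then $B$ is contained in a basis of $\gen{B'\cup D}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\supseteq B$ and $P'\supseteq B'$ be bases of $\FF$.

\eqref{it:st1}
Take a finite set $C$ with $B\subseteq C\subseteq P$ and $B'\subseteq\gen{C}$. Choose $C\subseteq P_0\subseteq P$ with $P_0$ and $P\setminus P_0$ infinite. A bijection $P\to P_0$ that fixes $C$ pointwise extends to an isomorphism $\FF\to\gen{P_0}$ that fixes $B'$ pointwise. The image of $P'$ is then a basis of $\gen{P_0}$ containing $B'$.

Pick $D_0\subseteq P\setminus P_0$ with $|D_0|=|D|$. By exchange, $B'\sqcup D_0$ is independent. So there is an isomorphism $\gen{B'\cup D_0}\to\gen{B'\cup D}$ that fixes $B'$ pointwise and maps $D_0$ onto $D$. It fixes $B$ pointwise, and hence takes the independent subset $B\sqcup D_0$ of $P$ to $B\sqcup D$.

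\eqref{it:st2}
A bijection $P'\to B'\sqcup D$ that fixes $B'$ pointwise extends to an isomorphism $\FF\to\gen{B'\cup D}$. This fixes $B$ pointwise, so the image of $P$ is a basis as required.
\end{proof}

\begin{lemma} \label{la:path}
For every basis $Y$ of $\FF$ there are bases $P,Q$ of $\FF$ such that each of the pairs $(X,P)$, $(P,Q)$, $(Q,Y)$ is adjacent.
\end{lemma}

\begin{proof}
\textbf{Interleaving $X$ and $Y$.}
Write $X=\{x_0,x_1,\dots\}$. Recursively choose finite sets $B_n$ and elements $d_n\notin B_n$ for $n\geq0$ such that
\begin{itemize}
\item
$B_n\cup\{d_n\}$ is contained in $X$ for even $n$ and in $Y$ for odd $n$,
\item
$B_n\cup\{d_n,x_n\}\subseteq\gen{B_{n+1}}$.
\end{itemize}
The subalgebras $\gen{B_n}$ increase and have union $\FF$.

For $n\leq l$ the set $B_n\sqcup\{d_n\}\sqcup\dots\sqcup\{d_l\}$ is independent. This is clear for $n=l$. It passes from $n+1$ to $n$ by Lemma~\ref{la:stable}\eqref{it:st1}, applied with $B=B_n\cup\{d_n\}$, $B'=B_{n+1}$ and $D=\{d_{n+1},\dots,d_l\}$. Therefore the $d_m$ are distinct, and
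\begin{equation} \label{eq:indep}
B_n\sqcup\{d_m\st m\geq n\} \text{ is independent for every } n.
\end{equation}

\noindent
\textbf{Three flags.}
For a set $J$ of non-negative integers let
\[ A(n,J):=\gen{B_n\cup\{d_m\st m\in J\}},\quad D_n(J):=\{d_m\st m\in J,\ m\geq n\}. \]
Since $d_m\in\gen{B_n}$ for $m<n$, it follows from \eqref{eq:indep} that
\begin{equation} \label{eq:basisA}
B_n\sqcup D_n(J) \text{ is a basis of } A(n,J).
\end{equation}
If $J\subseteq J'$ and $J'\setminus J$ is infinite, then $A(n,J)$ lies in $A(n+1,J)$, which is generated by a coinfinite part of the basis \eqref{eq:basisA} of $A(n+1,J')$. So $A(n+1,J')$ is not generated by $A(n,J)$ together with a finite set.

For $e\in\{0,1\}$ choose sets $J^e_0\subseteq J^e_1\subseteq\cdots$ of non-negative integers congruent to $e$ modulo $4$, with $J^e_0$ and all $J^e_{n+1}\setminus J^e_n$ infinite. By the previous paragraph,
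\[ A^0_n:=A(n,J^0_n),\quad A^1_n:=A(n,J^1_n),\quad A_n:=A(n,J^0_n\cup J^1_n) \]
define three flags.

\noindent
\textbf{The bases $P$ and $Q$.}
We construct bases $P_n$ of $A^0_n$ such that $P_n\subseteq P_{n+1}$, and $d_n\in P_{n+1}$ whenever $n\not\equiv0\pmod 4$. Start with $P_0:=B_0\sqcup D_0(J^0_0)$. Given $P_n$, put
\[ U:=D_{n+1}(J^0_n),\quad V:=D_{n+1}(J^0_{n+1}\setminus J^0_n). \]
Then $V$ is infinite and $B_{n+1}\sqcup V\sqcup U$ is a basis of $A^0_{n+1}$. By Lemma~\ref{la:stable}\eqref{it:st2} there is a basis $C$ of $\gen{B_{n+1}\cup V}$ containing $B_n\cup\{d_n\}$. By exchange, $C\sqcup U$ is a basis of $A^0_{n+1}$. It contains the basis $B_n\sqcup D_n(J^0_n)$ of $A^0_n$, and we obtain $P_{n+1}$ by exchanging this subset for $P_n$. If $n\not\equiv0\pmod 4$, then $d_n$ is not among the elements removed, so $d_n\in P_{n+1}$.

Thus $P:=\bigcup_nP_n$ is a basis of $\FF$ that is adapted to $(A^0_n)$ and contains all $d_m$ with $m\not\equiv0\pmod4$. The same construction with the sets $J^1_n$ gives a basis $Q$ of $\FF$ that is adapted to $(A^1_n)$ and contains all $d_m$ with $m\not\equiv1\pmod4$.

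\noindent
\textbf{Adjacency.}
If $m\geq n$ and $m\equiv2$ or $3\pmod4$, then $d_m\notin A_n$ by \eqref{eq:indep}. So $d_m$ lies in neither $A^0_n$ nor $A^1_n$. The lemma therefore follows from these three observations.
\begin{itemize}
\item
For even $n$ the generators of $A^0_n$ lie in $X$. So $X$ and $P$ are adapted to the flag $(A^0_{2n})$. Both contain all $d_m$ with $m\equiv2\pmod4$.
\item
$A_n$ is generated by $A^0_n$ and the elements $d_m\in P$ for $m\in J^1_n$. So $P$ is adapted to $(A_n)$, and by symmetry so is $Q$. Both contain all $d_m$ with $m\equiv2\pmod4$.
\item
For odd $n$ the generators of $A^1_n$ lie in $Y$. So $Q$ and $Y$ are adapted to the flag $(A^1_{2n+1})$. Both contain all $d_m$ with $m\equiv3\pmod4$. \qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fact} for $\kappa=\aleph_0$]
Let $g\in G$, and apply Lemma~\ref{la:path} to $Y:=g(X)$. By Lemma~\ref{la:adjacent} there are $v_1,v_2,v_3\in G$, padded with respect to $X,P,Q$, respectively, such that
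\[ v_1(X)=P,\quad v_2(P)=Q,\quad v_3(Q)=Y. \]
The automorphisms
\[ u_1:=v_1,\quad u_2:=v_1^{-1}v_2v_1,\quad u_3:=(v_2v_1)^{-1}v_3(v_2v_1) \]
are padded with respect to $X$, so Lemma~\ref{la:padded} applies to them. Their product $u_1u_2u_3=v_3v_2v_1$ maps $X$ onto $g(X)$. Hence $\pi:=(u_1u_2u_3)^{-1}g$ lies in $S$.
\end{proof}

\section{Proofs of the main results} \label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:ST}]
By Theorem~\ref{thm:fact}, write each element of $A$ as a product in $SKSKSKS$. At most $\kappa$ elements of $K$ occur in these products, so we can include all of them in a tuple $(u_i)_{i<\kappa}\in K^\kappa$. Take $c$ as in Lemma~\ref{la:transconj} and put $T:=cSc^{-1}$. Then $u_i=(ch_ic^{-1})h_i^{-1}\in TS$ for every $i$. Thus $A\subseteq STSTSTS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{The Bergman property.}
Let $U$ generate $G$, where we may assume $1\in U=U^{-1}$. The subgroups generated by the sets $U^n\cap S$ form a countable chain with union $S$. By Theorem~\ref{thm:sym}\eqref{it:Sberg} one of these sets generates $S$, and it does so in a bounded number of steps. Hence $S\subseteq U^m$ for some $m$.

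Suppose that for each $n$ there is $g_n\in G\setminus U^n$. Apply Theorem~\ref{thm:ST} to the set of all $g_n$ to obtain $T=cSc^{-1}$, and choose $l$ with $c\in U^l$. Then every $g_n$ lies in $U^{7m+6l}$, a contradiction. So $G=U^n$ for some $n$.

\noindent
\textbf{Chains of subgroups.}
Suppose that $G$ is the union of a chain $(G_i)_{i\in I}$ of proper subgroups with $|I|\leq\kappa$. Choose $g_i\in G\setminus G_i$ for each $i$. By Theorem~\ref{thm:ST}, all $g_i$ lie in the subgroup generated by $S$ and a single element $c$. By Theorem~\ref{thm:sym}\eqref{it:Sberg} some member of the chain contains $S$, and so some member $G_j$ contains both $S$ and $c$. Then $g_j\in G_j$, a contradiction. This completes the proof of \eqref{it:berg}.

\noindent
\textbf{Normal closure and commutators.}
Let $\tau\in S$ be an involution without fixed points in $X$. By Theorem~\ref{thm:sym}\eqref{it:Sperf}, its normal closure in $G$ contains $S$, and hence every conjugate of $S$. So it equals $G$ by Theorem~\ref{thm:ST}. Every element of $K$ is a commutator by Lemma~\ref{la:transconj}, and so is every element of $S$ by Theorem~\ref{thm:sym}\eqref{it:Sperf}. Thus all four factors in Theorem~\ref{thm:fact} are commutators, which proves \eqref{it:perf}.

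\noindent
\textbf{Subgroups of small index.}
Let $N\leq G$ have index at most $\kappa$, or index less than $2^{\aleph_0}$ if $\kappa=\aleph_0$. In both cases the index is less than $2^\kappa$. Theorem~\ref{thm:sym}\eqref{it:Ssip}, applied to $N\cap S$, gives $E\subseteq X$ with $|E|<\kappa$ and $S_{(E)}\leq N$.

We pass to the variety $\V_E$ of Section~\ref{sec:algebra} and write $K_E\leq G_{(E)}$ for the corresponding subgroup from Section~\ref{sec:trans}. By Theorem~\ref{thm:fact},
\begin{equation} \label{eq:GE}
G_{(E)}=S_{(E)}K_ES_{(E)}K_ES_{(E)}K_ES_{(E)}.
\end{equation}
Apply Lemma~\ref{la:count} to the cover of $G_{(E)}$ by the right cosets of $N\cap G_{(E)}$. It shows that every element of $K_E$ has the form $[w,h]$ with $w\in N$ and $h\in S_{(E)}$. So $K_E\leq N$, and \eqref{eq:GE} yields $G_{(E)}\leq N$. This proves \eqref{it:sip} and the first statement of \eqref{it:ac}.

\noindent
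\textbf{Automatic continuity.}
Let $\kappa=\aleph_0$, and let $\varphi\colon G\to M$ be a homomorphism to a separable topological group. Given a neighbourhood $U$ of the identity in $M$, choose an open neighbourhood $V=V^{-1}$ of the identity with $V^{22}\subseteq U$. By Theorem~\ref{thm:sym}\eqref{it:Sac} there is a finite $E\subseteq X$ with $\varphi(S_{(E)})\subseteq V$. Define $K_E$ as above.

Countably many right translates of $V$ cover $M$, and their preimages give a countable cover of $G_{(E)}$. If $a,b$ lie in the same member of this cover, then $\varphi(ab^{-1})\in V^2$. So Lemma~\ref{la:count} yields $\varphi(K_E)\subseteq V^6$. By \eqref{eq:GE} we have $\varphi(G_{(E)})\subseteq V^{22}\subseteq U$. Hence $\varphi$ is continuous, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fields}]
Read `subalgebra' as `subfield containing $k$', `isomorphism' as `isomorphism over $k$', $\gen{Y}$ as $k(Y)$, and `independent' as `algebraically independent over $k$'. Then Lemma~\ref{la:bases} holds. Its first three parts are standard. Exchange holds because $Y\sqcup Z$ is independent precisely when $Y$ is independent and $Z$ is algebraically independent over $k(Y)$. The passage from $\V$ to $\V_E$ is replaced by the passage from $k$ to $k(E)$. Since no other property of $\FF$ was used, all the proofs carry over.
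\end{proof}

\section{Open Questions} \label{sec:qus}

We have not tried to minimise the number of commutators in Theorem~\ref{thm:main}\eqref{it:perf}. For sets one is enough \cite{Or:SRC}. Is every element of $\Aut\FF$ a commutator, in every variety?

The algebra $\FF$ is the coproduct in $\V$ of $\kappa$ copies of the free algebra of rank one. Does the automorphism group of a coproduct of infinitely many copies of an arbitrary algebra in $\V$ have the Bergman property? The interleaving in Lemma~\ref{la:path} depends on the copies being finitely generated.

Finally, our proof of the small index property does not produce generic automorphisms. It therefore says nothing about the part of the question in \cite[Section 7]{MR:AG} that concerns ample generics.

\end{document}
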